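\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Tube}{Tube}

\begin{document}

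\title{Symplectic mapping class groups of simple elliptic Milnor fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be the complement of a smooth anticanonical curve in a del Pezzo surface of degree $d$. These manifolds are the Milnor fibres of simple elliptic singularities, and the mirrors of semi-definite log Calabi--Yau surfaces. We prove that every compactly supported symplectomorphism of $M$ is isotopic to an algebraic monodromy. For $d\geq 3$ the symplectic mapping class group is the fundamental group of the complement of the discriminant, and for $d\geq7$ we find the homotopy type of the symplectomorphism group. It follows that Dehn twists, together with the Lagrangian translations and nodal slide recombinations of Hacking and Keating, generate the symplectic mapping class group itself, and not only its image in the autoequivalences of the Fukaya category.
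\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context and main theorem}

To compute a symplectic mapping class group $\pi_0\Symp_c(M)$, one has to construct symplectomorphisms, and then show that there are no others. Hacking and Keating \cite{HK} took the first step for the Weinstein mirror $M$ of a log Calabi--Yau surface $(Y,D)$. They found two new families, Lagrangian translations and nodal slide recombinations. They expect these to come from monodromy in a moduli space of complex structures and, with Dehn twists, to account for all compactly supported autoequivalences of the wrapped Fukaya category. A statement about autoequivalences cannot bound $\pi_0\Symp_c(M)$ from above, since it says nothing about classes which act trivially. This paper takes the second step, for the geometric group, whenever $D$ is semi-definite.

\subsubsection*{The setting}
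In the semi-definite case $M=X\setminus E$. Here $X$ is a del Pezzo surface of degree $d$, $E$ is a smooth anticanonical curve, and the symplectic form is the restriction of a K\"ahler form $\omega$ in the class $c_1(X)$. Let $N$ be the normal bundle of $E$. Consider triples consisting of a del Pezzo surface $X'$, a smooth anticanonical curve $E'$, and an isomorphism $(E',N')\cong(E,N)$. Let $\bS$ be the component of their moduli space containing $X$. By Pinkham \cite{Pi}, $\bS$ is the complement of the discriminant in the negative weight part of a smoothing component of the cone over $(E,N)$, and $M$ is the Milnor fibre. The universal family has a classifying map
$$\mu\colon \bS\longrightarrow B\Symp_c(M).$$
On fundamental groups this is the monodromy representation of \cite[\S7.3]{HK}.

\subsubsection*{Main theorem}

\begin{theorem}\label{thm:main}
Let $M=X\setminus E$ be as above.
\begin{enumerate}
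\item For every $d$, the monodromy $\pi_1(\bS)\to\pi_0\Symp_c(M)$ is surjective.
\item For $d\geq3$ it is an isomorphism, and $\pi_2(\bS)\to\pi_1\Symp_c(M)$ is surjective.
\item For $d\geq7$ the map $\mu$ is a weak homotopy equivalence.
\end{enumerate}
\end{theorem}

On the mirror side, let $Q\subset\Pic Y$ be the orthogonal complement of the components of $D$. Let $\Phi\subset Q$ be the roots, $W$ the Weyl group, and $\Adm$ the group of admissible isometries of $\Pic Y$. Let $\Br\subset\pi_0\Symp_c(M)$ be the subgroup generated by all Dehn twists.

\begin{theorem}\label{thm:gen}
For every $d$, the group $\pi_0\Symp_c(M)$ is finitely generated. It is generated by Lagrangian translations, nodal slide recombinations and Dehn twists, and
$$\pi_0\Symp_c(M)/\Br\;\cong\;(Q/\langle\Phi\rangle)\rtimes \Adm/W.$$
\end{theorem}

\begin{example}\label{ex:high}
For $X=\bP^2$ we have $\bS=\bC^*$. Hence $\Symp_c(\bP^2\setminus E)\simeq\bZ$, generated by the boundary twist. For $X=\bF_1$, the space $\bS$ is a $\bC^*$-bundle over an elliptic curve. The components of $\Symp_c(\bF_1\setminus E)$ are therefore weakly contractible, and the subgroup $\bZ^2\rtimes\bZ$ constructed in \cite{HK} is the whole mapping class group.
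\end{example}

\begin{example}\label{ex:low}
For $d=3,2,1$, the manifold $M$ is the Milnor fibre of the hypersurface singularity $\tilde E_6$, $\tilde E_7$, $\tilde E_8$. Meridians in a generic line generate $\pi_1(\bS)$. So $\pi_0\Symp_c(M)$ is generated by the $11-d$ Dehn twists in a distinguished basis of vanishing cycles.
\end{example}

\subsection{Proof sketch}

The map $\mu$ is modelled on the inclusion of complex structures among almost complex structures which make $E$ holomorphic and are tamed in the class $c_1$. We must deform families of the second kind into the first, without ever creating a $(-2)$ curve. On $\bF_1$ there are no such curves, and we do this by hand, using the double cover from $E$ to the base of the ruling.

The other surfaces are reached by blowing up points of $E$. The forbidden centres are the points where exceptional curves meet $E$. In the almost complex category these points obey no group law, and they can collide. Collisions have codimension two, so a Zariski--van Kampen argument still gives surjectivity. In degree one there is a further forbidden locus, whose cardinality need not be locally constant; we deal with it by moving two centres at once. For injectivity we study a three-parameter family. The collisions then form a tangle, and we remove its local maxima by a second application of the surjectivity argument.

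\subsection{Relation to earlier work}

The group $\Symp_c$ has been computed for $\bC^2$ by Gromov \cite{Gr}, for $T^*S^2$ by Seidel \cite{Se}, for $T^*T^2$ by Wendl \cite{We}, and for the $A_n$ Milnor fibres by Evans \cite{Ev} and Wu \cite{Wu}. Evans also treats closed del Pezzo surfaces of degrees $4$, $5$ and $6$. For closed rational surfaces with $c_1\cdot\omega>0$, Li--Li--Wu \cite{LLW} show that squared Dehn twists generate the symplectic Torelli group. They compute this group when the Lagrangian root system has type $A$ or $D$. Our cases $d\le3$ have type $E$. Fillings of simple elliptic links were classified up to deformation by Ohta--Ono \cite{OO2}.

Several ideas below are borrowed. Passing from symplectomorphisms to almost complex structures modulo diffeomorphism is due to Kronheimer and McDuff \cite{Mc2}. The comparison with integrable structures was made for ruled surfaces by Abreu--Granja--Kitchloo \cite{AGK}. Anjos--K\k{e}dra--Pinsonnault \cite{AKP} relate structures on small blow-ups of $\bP^2$ to configurations of points. Studying a curve as a branched cover in a ruled surface follows Siebert--Tian \cite{ST}. Lemma \ref{lem:nori} is a topological form of Nori's lemma \cite{No}.

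\subsection{What is not proved}

We do not prove injectivity for $d\le2$, or determine the higher homotopy groups for $d\le6$. More importantly, we say nothing about negative definite $D$, where $M$ is the Milnor fibre of a cusp. That manifold has $b^+=1$ and does not embed in a symplectic rational surface, so our method does not apply.

\subsection*{Organisation of the paper}
Section \ref{sec:pairs} collects facts about almost complex pairs and their blow-ups. Section \ref{sec:red} turns Theorem \ref{thm:main} into a statement about families. Parts (3), (1) and (2) are proved in Sections \ref{sec:high}, \ref{sec:surj} and \ref{sec:inj}. Section \ref{sec:app} deduces Theorem \ref{thm:gen}.

\subsection*{Notation and conventions}
A curve is a closed, irreducible, reduced $J$-holomorphic curve. Families are smooth, and constant in the normal direction near each boundary face of the base. Homotopy groups of spaces of structures are defined using smooth families. We write $E$ also for its images and proper transforms under blowing down and up. Over a disc $B$ we identify the family of these tori smoothly with $B\times E$.

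\section{Almost complex pairs}\label{sec:pairs}

\subsection{Definitions and curves}

\begin{definition}
A \emph{pair} of degree $d>0$ is a closed connected four-manifold $X$, an almost complex structure $J$ tamed by some symplectic form, and an embedded $J$-holomorphic torus $E$ which is dual to $c_1$ and has $E^2=d$. The pair is
\begin{itemize}
\item \emph{monotone} if some taming form has class $c_1$;
\item \emph{regular} if $J$ is integrable near $E$ (in a family, on a uniform neighbourhood);
\item \emph{algebraic} if it is monotone and $J$ is integrable, so that $X$ is a del Pezzo surface.
\end{itemize}
An algebraic pair is \emph{very general} if restriction $\Pic X\to\Pic E$ is injective.
\end{definition}

Very general pairs are dense among algebraic ones, and their blow-downs are very general.

A symplectic four-manifold with $c_1\cdot[\omega]>0$ and $c_1^2>0$ is deformation equivalent to a del Pezzo surface \cite{Liu,OO1,LL}. So for any pair, $c_1^\perp$ is negative definite. There are finitely many \emph{exceptional classes}, with $C^2=-1$ and $c_1\cdot C=1$, and finitely many \emph{conic classes}, with $F^2=0$ and $c_1\cdot F=2$. Their Gromov--Witten invariants, through zero points and one point respectively, equal $1$. By adjunction, a curve disjoint from $E$ is an embedded $(-2)$ sphere. All other curves have $c_1\geq1$.

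\begin{lemma}\label{lem:curves}
Suppose that no curve is disjoint from $E$, as is the case for monotone pairs.
\begin{enumerate}
\item Each exceptional class contains a unique curve $C$. It is an embedded sphere, and meets $E$ transversally at a single point $z_C$.
\item For each conic class $F$, exactly one effective cycle of class $F$ passes through each point. This \emph{conic} is an embedded sphere or a union of two exceptional curves.
\end{enumerate}
\end{lemma}

\begin{proof}
Existence follows from the Gromov--Witten invariants. A cycle with $c_1=1$ is irreducible, so (1) follows from adjunction and positivity of intersections. Suppose a cycle of class $F$ is a sum of two curves $A+A'$, each with $c_1=1$. By adjunction and the Hodge index theorem, $A$ is exceptional unless $d=1$ and $A=c_1$. In the latter case $A'^2=-3$, contradicting adjunction. Finally, two conics of class $F$ which meet must share a component, and then they coincide.
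\end{proof}

The conic of class $F$ through $p\in E$ cuts out a divisor $p+\iota_F(p)$ on $E$. This defines an involution $\iota_F$ of $E$. By Gromov compactness, $z_C$ and $\iota_F(p)$ are continuous in $p$ and in $J$, even for the $C^0$ topology \cite{IS}. By automatic transversality \cite{HLS}, they are smooth in families wherever the curve involved is irreducible. We call a monotone pair \emph{separated} if the points $z_C$ are distinct. This is a $C^0$-open condition.

\subsection{Blowing up and down}

\begin{lemma}\label{lem:reg}
Consider a family of pairs over a disc.
\begin{enumerate}
\item It can be made regular by an arbitrarily $C^0$-small deformation.
\item Suppose it is regular and monotone, and $C$ is an exceptional curve. An arbitrarily $C^0$-small deformation makes $J$ integrable near $C$. It keeps $C$ holomorphic, and is supported near $C$ and away from $E$.
\end{enumerate}
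Both deformations can be taken constant over a closed set near which the conclusion already holds.
\end{lemma}

\begin{proof}
(1) Identify a neighbourhood of $E$ with its normal bundle, complex linearly along $E$. Let $m_t$ be multiplication by $t$ on the fibres. Where $J$ is integrable near $E$, the germs $m_t^*J$ are integrable. They extend smoothly to $t=0$, where they give a holomorphic structure on the normal bundle. Let $t$ fall from $1$ to $0$ as we leave the given closed set. Then extend the holomorphic structure on the normal bundle over the rest of the base; these structures form an affine space.

This gives integrable germs $J'$ with $J'=J$ at the points of $E$. Interpolating between $J'$ and $J$ in a thin neighbourhood of $E$ is a $C^0$-small change.

(2) Apply the same construction to $C$. Near $z_C$ take holomorphic coordinates with $E=\{x=0\}$ and $C=\{y=0\}$, and choose the tubular neighbourhood so that $m_t(x,y)=(x,ty)$. We can then take $J'=J$ near $z_C$.
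\end{proof}

Small deformations preserve a given family of taming forms. So they preserve monotonicity, as well as separatedness.

A regular family of degree at least $2$ can be blown up along a section $p$ of $E$. We write $C_p$ for the new curve. The blow-up is tamed by the pullback of a taming form plus a small closed $(1,1)$-form which is supported near $C_p$ and positive on it. So it is a regular family of pairs. Conversely, after Lemma \ref{lem:reg} we can contract an exceptional curve throughout a family.

\subsection{A criterion for monotonicity}

We use Sullivan's application of the Hahn--Banach theorem \cite{Su}: a class $a\in H^2(X;\bR)$ contains a taming form if and only if $a\cdot[T]>0$ for every non-zero closed positive $(1,1)$-current $T$.

\begin{lemma}\label{lem:down}
The blow-down of a monotone pair is a monotone pair.
\end{lemma}

\begin{proof}
Let $\beta\colon X'\to X$ be the contraction, and let $T\neq0$ be a closed positive current on $X$. Near the centre $J$ is integrable, so $T$ has a plurisubharmonic potential there. Pulling back the potential defines a closed positive current of class $\beta^*[T]$. Hence $c_1(X)\cdot[T]=c_1(X')\cdot\beta^*[T]>0$.
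\end{proof}

\begin{proposition}\label{prop:crit}
\begin{enumerate}
\item A regular pair is monotone if and only if no curve is disjoint from $E$.
\item Let $X$ be regular and monotone of degree $d\geq2$. Its blow-up at $p\in E$ fails to be monotone exactly when $p=z_C$ for some $C$, or $d=2$ and some curve of class $c_1$ has a double point at $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose no curve in $X$ is disjoint from $E$, and $d\ge2$. A curve in the blow-up disjoint from $E$ has class $A-mC_p$, with $m=c_1\cdot A\geq1$ and $A^2=m^2-2$. The Hodge index theorem gives $d(m^2-2)\le m^2$. So either $m=1$ and $A$ is exceptional, or $m=d=2$ and $A=c_1$. Conversely, the curves listed in (2) have proper transforms disjoint from $E$. Thus (2) follows from (1).

In (1), necessity is clear. For sufficiency, first let $d\le5$. By Lemma \ref{lem:curves}, each conic class $F$ contains an embedded sphere, and a neighbourhood of it is foliated by such spheres. Pull back a bump form from the leaf space. This gives a closed form dual to $F$ which is non-negative on complex lines. So $F\cdot[T]\geq0$ for every closed positive current $T$.

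The Weyl group of $X$ acts irreducibly on $c_1^\perp$. Hence the conic classes span $H^2(X;\bR)$, and their sum is a positive multiple of $c_1$. If $c_1\cdot[T]\le0$, it follows that $[T]=0$. Then $T=0$, because $J$ is tamed.

For $d\geq6$, blow up a point of $E$ other than the $z_C$. By the first paragraph and induction on $d$, the result is monotone. Now apply Lemma \ref{lem:down}.
\end{proof}

\subsection{General position}\label{sec:generic}

A tubular neighbourhood of $E$ is aspherical, so every holomorphic sphere leaves it. We can therefore achieve transversality by perturbations of $J$ supported away from $E$, which preserve regularity. For a generic such perturbation of a family, moduli spaces of distinct simple spheres are cut out transversally, also after imposing incidences on $E$ or tangency to $E$; see \cite[Chapters 3 and 6]{MS} and \cite[\S6]{CM}. We call the resulting family \emph{generic}. No perturbation is needed over a closed set where the conditions in use already hold. For example, in a generic monotone family each equation $z_C=z_{C'}$ defines a submanifold of codimension two.

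\section{From symplectomorphisms to families}\label{sec:red}

\subsection{The moduli space}\label{sec:period}

We recall the period description of $\bS$ \cite{Me}. The triples it parametrises have no automorphisms. Let $A$ be the space of homomorphisms $\phi\colon\Pic X\to\Pic E$ with $\deg\phi(c)=c_1\cdot c$ and $\phi(c_1)=N$. A triple with a marking of its Picard group defines a point of $A$ by restriction. The points which occur are those with $\phi(\alpha)\neq0$ for all roots $\alpha\in c_1^\perp$.

The point determines the surface. For a blow-up of $\bP^2$, for instance, it records the plane embedding of $E$ and the centres. The isomorphisms of normal bundles form a $\bC^*$-bundle $\mathbf T\to A$. So a finite cover $\tilde\bS$ of $\bS$ is the complement of the hypersurfaces $\phi(\alpha)=0$ in a component of $\mathbf T$. This description is topologically locally trivial as $(E,N)$ varies.

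\subsection{The reduction}

Consider the following property of a class of monotone pairs.
\begin{itemize}
\item[$(*_k)$] Every family in the class over the disc $D^k$, algebraic over $\partial D^k$, can be deformed within the class to an algebraic family, relative to $\partial D^k$.
\end{itemize}
A deformation is an extension over $D^k\times[0,1]$. It makes no difference if the boundary family is allowed to move through algebraic families. By Lemma \ref{lem:reg}, we may assume that all families and deformations are regular.

\begin{proposition}\label{prop:red}
If monotone pairs diffeomorphic to $X$ satisfy $(*_j)$ for all $j\le k$, then $\mu$ is $k$-connected.
\end{proposition}

\begin{proof}
Fix the oriented manifolds $E\subset X$, and let $\cG=\Diff_c(M)$. Let $\cA$ be the space of $J$ making them a monotone pair, and $\cI\subset\cA$ the integrable ones. The hypothesis implies that $\cI\to\cA$ is $k$-connected. So the map of homotopy quotients $\cI\hq\cG\to\cA\hq\cG$ is $k$-connected. We identify their base components; the resulting map is $\mu$.

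Let $\Omega$ be the space of symplectic forms positive on $E$ whose class and first Chern class are both dual to $E$. The space of $(\omega',J)\in\Omega\times\cA$ with $\omega'$ taming $J$ projects to each factor by a weak equivalence. Let $\Omega_c\subset\Omega$ consist of the forms equal to $\omega$ near $E$. This inclusion is a weak equivalence, by Moser's theorem on $E$ and the symplectic neighbourhood theorem with parameters.

For $\omega'\in\Omega_c$, the class $[\omega'-\omega]$ lies in
$$\ker\big(H^2_c(M;\bR)\to H^2(X;\bR)\big)=H^1(E;\bR).$$
Let $\Omega_c^0$ be the locus where it vanishes. Given a closed one-form $a$ on $E$, pull it back along a tubular projection whose fibres are $\omega$-orthogonal to $E$, and cut off the dual vector field. The flow preserves $E$, and preserves $\omega$ near $E$. So it acts on $\Omega_c$, translating the class by $\pm t[a]$. Using a basis of $H^1(E;\bR)$ we get $\Omega_c\cong\Omega_c^0\times\bR^2$. Thus the $\cG$-equivariant inclusion $\Omega_c^0\subset\Omega_c$ is an equivalence.

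By Moser's theorem, the $\cG$-orbit of $\omega$ is a union of components of $\Omega_c^0$. Its stabiliser is $\Symp_c(M)$. Hence the base component of $\cA\hq\cG$ is $B\Symp_c(M)$.

The group $\cG$ is equivalent to the group of diffeomorphisms of $X$ which act trivially on $E$ and its normal bundle. So $\cI\hq\cG$ classifies families of algebraic pairs with a smooth identification $(E',N')\cong(E,N)$. The identification induces a complex structure on $E$ and a holomorphic line bundle structure on $N$. These data form a contractible space, and fixing them gives the triples of the introduction. By the local triviality in Section \ref{sec:period}, the base component of $\cI\hq\cG$ is equivalent to $\bS$.
\end{proof}

\section{Degree at least seven}\label{sec:high}

\begin{proposition}\label{prop:F1}
Monotone pairs diffeomorphic to $\bF_1$ satisfy $(*_k)$ for all $k$.
\end{proposition}

\begin{proof}
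Take a regular family over $D^k$, algebraic near the boundary. There is one conic class, and no conic is reducible. The conics are the fibres of a smooth fibration $\pi\colon X\to S$ over a sphere, varying smoothly with the parameter \cite{Mc1}. It has local trivialisations which are holomorphic on the fibres. Orient $S$ by the complex structure on $TX/\ker d\pi$. Each fibre either meets $E$ transversally twice or is simply tangent to it.

\emph{Tangent fibres.} Near a tangent fibre, choose a section disjoint from $E$, and a fibrewise affine coordinate $w$ on its complement. Near the tangency, $E$ is cut out by a $J$-holomorphic function $v(t,w)$, where $t\in S$. This function is smooth in $t$ and holomorphic in $w$. The Cauchy integral proof of Weierstrass preparation writes it as a unit times $(w-m(t))^2-\delta(t)$, with $m$ and $\delta$ smooth. Replace $w$ by $w-m$.

At the tangency, $dv$ is a non-zero multiple of $d\delta\circ d\pi$. It is also complex linear and non-zero. So $\delta$ is an oriented local coordinate on $S$, and
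\begin{equation}\label{eq:normal}
E=\{w^2=\delta\}.
\end{equation}
In particular there are four tangent fibres, and they vary smoothly. Declare $(\delta,w)$ to be holomorphic. This defines a complex structure near each tangent fibre. Its germ depends on the chosen section, and on the scale of $w$ up to a constant. These choices form a contractible space. We can therefore make them over $D^k$, holomorphically near $\partial D^k$, where we recover $J$.

\emph{An integrable structure.} Extend the complex structures given by the coordinates $\delta$ to a family of complex structures $j$ on $S$, equal to the given one near $\partial D^k$. Consider integrable structures which agree with $J$ on the fibres, make $\pi$ holomorphic for $j$, and make $E$ holomorphic. In a local trivialisation they are given by $(0,1)$-forms on $S$ with values in holomorphic vector fields on the fibre. The condition on $E$ is a pointwise affine condition on this form.

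Such structures exist near the tangent fibres, by \eqref{eq:normal}. They exist near any other fibre, by choosing a trivialisation in which $E=\{w=0,\infty\}$. Patching with a partition of unity on $D^k\times S$ gives a family $J_1$ of them, equal to $J$ near $\partial D^k$.

\emph{The deformation.} Put $A_s=(1-s)J+sJ_1$. It preserves $\ker d\pi$, where it equals $J$. On the quotient plane it is a convex combination of two complex structures with the same orientation. So its eigenvalues are imaginary and non-zero, and
$$J_s=A_s(-A_s^2)^{-1/2}$$
is a smooth path of almost complex structures from $J$ to $J_1$. At each point $J_s$ is a real polynomial in $A_s$. It therefore preserves both $\ker d\pi$ and $TE$. It is tamed by a form taming $J$ plus a large multiple of the pullback of an area form on $S$.

We now have a deformation through pairs. Make it regular, relative to its boundary, by Lemma \ref{lem:reg}. On $\bF_1$ the lattice $c_1^\perp$ is generated by a class of square $-8$, so no curve is disjoint from $E$. By Proposition \ref{prop:crit}, the deformation is monotone.
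\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
We verify $(*_k)$ for all $k$ in the remaining cases.

Let $d=7$. Contract an exceptional curve to get a family diffeomorphic to $\bF_1$, with a section $p$, and deform this family to an algebraic one. By Proposition \ref{prop:crit}(2), the allowed centres form a fibre bundle whose fibre is a once-punctured torus. So $p$ extends over the deformation, and we blow up along it.

Let $X$ be $\bP^2$ or $\bP^1\times\bP^1$. Blow up along any section of $E$. The result is monotone, and is diffeomorphic to $\bF_1$ or has degree $7$. Deform it to an algebraic family. Then contract the new exceptional curve throughout, using Lemmas \ref{lem:reg} and \ref{lem:down}.
\end{proof}

\section{Surjectivity of monodromy}\label{sec:surj}

\subsection{Moving the centres}

For a subset $P\subset B\times S$, write $P_V$ for its part over $V\subset B$, and $P_b$ for its fibres. If $P$ is open, with non-empty connected fibres, then every path in $B$ lifts to $P$ with prescribed endpoints, after reparametrisation.

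\begin{lemma}\label{lem:nori}
Let $B$ and $S$ be connected manifolds, and let $P\subset B\times S$ be open, with non-empty connected fibres. Let $K\subset B$ be a finite union of closed submanifolds of codimension two, and let $B^*\subset B\setminus K$ be dense. Suppose each point of $B\setminus K$ has a connected neighbourhood $V$ such that $\pi_1(P_b)\to\pi_1(P_V)$ is onto for all $b\in V\cap B^*$. Then for $b_0\in B^*$ the sequence
$$\pi_1(P_{b_0})\to\pi_1(P)\to\pi_1(B)\to1$$
is exact.
\end{lemma}

The hypothesis on $V$ holds, with $B^*=B\setminus K$, whenever $P$ is a fibre bundle over $B\setminus K$.

\begin{proof}
Let $\ell$ be a loop in $P$ whose projection is null-homotopic. We may assume that the projection misses $K$. Each meridian of $K$, with any tail, has a null-homotopic lift, since $P$ has local sections. Multiplying $\ell$ by such lifts, we may assume that its projection is null-homotopic in $B\setminus K$.

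Break the null-homotopy into moves, each replacing a subpath in some $V$ by another with the same endpoints $b,b'\in B^*$. Let $\alpha$ be the current lift of the old subpath, and $\alpha'$ a lift of the new one with the same endpoints. By hypothesis $\alpha\simeq\lambda\alpha'$ for a loop $\lambda$ in $P_b$. So each move lifts to a homotopy of $\ell$. After the last move, $\ell$ lies in $P_{b_0}$.
\end{proof}

Let $\cC$ be the class of all monotone pairs, or all separated pairs, of some degree $d\le7$. Let $\bar\cC$ be the corresponding class in degree $d+r$, where $r$ is $1$ or $2$. For a regular family in $\bar\cC$ over a disc $B$, let $P\subset B\times E^r$ be the open set of centres whose successive blow-up lies in $\cC$.

\begin{lemma}\label{lem:step}
Suppose the fibres of $P$ are always non-empty and connected. Suppose also that $\pi_1(P_{b_0})\to\pi_1(P)$ is onto for generic families over a two-disc whose member at $b_0$ is algebraic and very general. Then $(*_0)$ and $(*_1)$ for $\bar\cC$ imply $(*_0)$ and $(*_1)$ for $\cC$.
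\end{lemma}

\begin{proof}
For $(*_0)$, contract $r$ exceptional curves, join the result to an algebraic pair, and lift the path to $P$.

For $(*_1)$, take a path in $\cC$ with algebraic ends. After prolonging it by an algebraic path, we may assume that it starts at a very general pair. Contract $r$ exceptional curves. By $(*_1)$ for $\bar\cC$, the contracted path extends to a regular family over a disc $B$, algebraic over the rest of $\partial B$. Let $b_0$ be its starting point.

The original path is a path in $P$. Close it up to a loop $\ell$ by lifting the rest of $\partial B$; the added path consists of algebraic pairs. Now perturb the family to be generic, keeping it fixed at $b_0$. If the perturbation is small, $\ell$ stays in $P$, and the corresponding loop of pairs changes by a based homotopy. By hypothesis $\ell$ is then homotopic to a loop in $P_{b_0}$, which consists of algebraic pairs.
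\end{proof}

\begin{proposition}\label{prop:2to6}
Monotone pairs of degree $2\le d\le6$ satisfy $(*_0)$ and $(*_1)$.
\end{proposition}

\begin{proof}
Use descending induction from degree $7$, and Lemma \ref{lem:step} with $r=1$. By Proposition \ref{prop:crit}(2), $P$ is the complement of the graphs of the $z_C$. These points are distinct at $b_0$. In a generic family over a two-disc, they are distinct outside a finite set $K$. So $P$ is a fibre bundle over $B\setminus K$, and Lemma \ref{lem:nori} applies.
\end{proof}

\subsection{Degree one}

\begin{proposition}\label{prop:one}
Monotone pairs of degree $1$ satisfy $(*_0)$ and $(*_1)$.
\end{proposition}

\begin{proof}
We apply Lemma \ref{lem:step} with $r=2$. So consider a regular monotone family of degree $3$ over a disc $B$. For each exceptional curve $C$, write $\iota_C$ for the involution of the conic class $c_1-C$.

\emph{Step 1: the walls.} For $p\in E$ we define an effective cycle $A_p$ of class $c_1$, with multiplicity at least two at $p$. If $p$ is not one of the $z_C$, let $A_p$ be the image of the exceptional curve of class $c_1-2C_p$ in the blow-up at $p$. If $p=z_C$, let $A_p$ be the sum of $C$ and the conic of class $c_1-C$ through $p$.

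Any cycle of class $c_1$ which is singular at $z_C$ contains $C$, since $c_1\cdot C=1$. It is therefore the cycle just described. By Gromov compactness, $A_p$ is continuous in $(b,p)$. It cuts out a divisor $2p+g(p)$ on $E$. The maps $g$ and $\iota_C$ are continuous, and smooth where $p$ is none of the $z_C$.

For such $p$, the exceptional curves of the blow-up at $p$ meet $E$ in the points $p$, $z_C$, $\iota_C(p)$ and $g(p)$. By Proposition \ref{prop:crit}(2), $P$ is the complement in $B\times E^2$ of the union $Z$ of the \emph{walls}
$$p=z_C,\qquad q=z_C,\qquad q=p,\qquad q=\iota_C(p),\qquad q=g(p),\qquad p=g(q).$$
The last wall accounts for anticanonical curves through $p$ with a double point at $q$. The set $Z$ is symmetric in $p$ and $q$. Its fibres are finite unions of surfaces, so the fibres of $P$ are non-empty and connected.

\emph{Step 2: the last two walls meet only where $p=q$.} Suppose $g(p)=q$ and $g(q)=p$, with $p\neq q$. Let $\beta$ be the blow-up at $p$ and $q$. The cycles
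$$\beta^*A_p-2C_p-C_q,\qquad \beta^*A_q-C_p-2C_q$$
are effective, do not contain $E$, and have intersection number zero with $E$. So they consist of curves disjoint from $E$. Subtracting gives $C_q-C_p=R_+-R_-$ in homology, where $R_\pm$ are effective sums of such curves with no common component. Then
$$-2=R_+^2+R_-^2-2R_+\cdot R_-.$$
A non-zero $R_\pm$ has square at most $-2$, so one of them vanishes. By symmetry we may assume $R_-=0$. Then $C_q\cdot R_+=-1$, contradicting positivity of intersections.

\emph{Step 3: a local statement.} Now let $B$ be a two-disc and the family generic. We can arrange the following.
\begin{itemize}
\item Outside a finite set $\Sigma\subset B$, the $z_C$ are distinct and $g(z_C)\neq z_C$. Indeed, on a separated pair, $g(z_C)=z_C$ means that a smooth conic of class $c_1-C$ is tangent to $E$ at $z_C$.
\item Where $p$ is none of the $z_C$, the walls of the form $q=f(b,p)$ are pairwise transverse. Indeed, they are the graphs of the points on distinct exceptional curves of the blow-up at $p$.
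\end{itemize}
Both conditions already hold at the very general point $b_0$, where the walls are distinct translates of subtori. Let $B^*$ be the set of $b\notin\Sigma$ over which no two walls share an open piece. It contains $b_0$, and is dense by Sard's theorem.

Fix $b_1\notin\Sigma$ and $(p_1,q_1)\in E^2$. We claim that $(p_1,q_1)$ has a connected neighbourhood $O$ such that
\begin{equation}\label{eq:local}
\pi_1\big((\{b\}\times O)\setminus Z\big)\longrightarrow\pi_1\big((V\times O)\setminus Z\big)
\end{equation}
is onto, for all small discs $V\ni b_1$ and all $b\in V\cap B^*$.

We first find local coordinates $(u,v)$ on $E^2$, with values in a product of discs $O=D_1\times D_2$, having the following property. Every wall meeting $V\times O$ is the graph of a continuous map $V\times D_1\to D_2$, except for at most one wall of the form $u=z_C(b)$.
\begin{itemize}
\item If $p_1\neq g(q_1)$, take $(u,v)=(p,q)$.
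\item If $q_1\neq g(p_1)$, take $(u,v)=(q,p)$.
\item Otherwise $p_1=q_1=g(p_1)$ by Step 2, and this point is none of the $z_C$. So all walls through $(b_1,p_1,q_1)$ are smooth there, and submerse onto $B$. Take any smooth coordinates whose $v$-plane is transverse to all of them.
\end{itemize}
In each case choose $D_2$ small, and then $D_1$ and $V$ much smaller.

Let $B'$ be $V\times D_1$, with the locus $u=z_C(b)$ removed if it is present. The graphs coincide over a finite union $K\subset B'$ of closed submanifolds of codimension two. This follows from genericity and symmetry; for the last two walls, Step 2 identifies their intersection with that of $q=p$ and $q=g(p)$. Over $B'\setminus K$, the space $(V\times O)\setminus Z$ is a bundle of punctured discs.

By Lemma \ref{lem:nori}, its fundamental group is generated by that of one fibre over $B'\setminus K$ and by lifts of generators of $\pi_1(B')$. For $b\in B^*$, the slice of $B'$ over $b$ is not contained in $K$, and it carries $\pi_1(B')$. So all these generators can be taken over $b$. This proves the claim.

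\emph{Step 4: conclusion.} Cover $E^2$ by finitely many such sets $O_i$, and take $V$ small enough for all of them. Surfaces do not disconnect a four-manifold. So each component of $(V\times(O_i\cap O_j))\setminus Z$ meets every fibre over $V$.

Let $b\in V\cap B^*$. A loop in $P_V$ based in $P_b$ can thus be written as a product of paths with ends in $P_b$, each lying in some $V\times O_i$. By \eqref{eq:local}, each of these is homotopic to a path in $P_b$. So $\pi_1(P_b)\to\pi_1(P_V)$ is onto. Lemma \ref{lem:nori}, with $K=\Sigma$, now shows that $\pi_1(P_{b_0})\to\pi_1(P)$ is onto.
\end{proof}

Propositions \ref{prop:2to6} and \ref{prop:one}, with Section \ref{sec:high} and Proposition \ref{prop:red}, prove Theorem \ref{thm:main}(1).

\section{Injectivity of monodromy}\label{sec:inj}

\subsection{Separated pairs}

We use some standard facts about del Pezzo lattices. In degree at least $3$, distinct exceptional classes have intersection number $0$ or $1$. In degree at least $5$, distinct conic classes have $F\cdot F'=1$, and $F\cdot C\le1$ for exceptional $C$.

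Let $X$ be a regular separated pair of degree at least $5$. Its \emph{special points} are:
\begin{itemize}
\item the points $z_C$;
\item the points $\iota_F(z_C)$ with $F\cdot C=1$;
\item the fixed points of the involutions $\iota_F$.
\end{itemize}
As $X$ is separated, the conics defining the last two types are irreducible. The local computation leading to \eqref{eq:normal} shows that the fixed points are non-degenerate. So special points vary smoothly in families.

Suppose $p$ is none of the $z_C$. The exceptional curves of the blow-up at $p$ meet $E$ in the points $p$, $z_C$ and $\iota_F(p)$. We have $\iota_F(p)\neq\iota_{F'}(p)$ for $F\neq F'$, because $(F-C_p)\cdot(F'-C_p)=0$. Also $\iota_F(z_C)=z_{F-C}$ when $F\cdot C=0$. It follows that the blow-up at $p$ is monotone and separated if and only if $p$ is not special.

On a very general algebraic pair the special points are distinct. To see this, it suffices to check that the classes $2C$, $2(F-C)$ and $F$ are distinct. Their squares are $-4$, $-12$ and $0$. An equality $F-C=F'-C'$ with $F\neq F'$ would give $F\cdot C'=2$, which is impossible.

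In a generic family, special points collide in codimension two. If two of them lie on different defining curves, a collision is an incidence condition as in Section \ref{sec:generic}. If they lie on the same conic, a collision forces that conic to be tangent to $E$ at some $z_C$, which also has codimension two.

\begin{lemma}\label{lem:sep}
Separated pairs of degree at least $4$ satisfy $(*_0)$ and $(*_1)$.
\end{lemma}

\begin{proof}
In degrees $8$ and $9$ every monotone pair is separated. Descend using Lemma \ref{lem:step} with $r=1$. Here $P$ is the complement of the special points. For a generic family over a two-disc it is a fibre bundle outside a finite set, so Lemma \ref{lem:nori} applies.
\end{proof}

\begin{lemma}\label{lem:wall}
Consider regular monotone pairs of degree between $4$ and $7$ on which $z_C=z_{C'}$ is the only coincidence among the points on exceptional curves. Each of them can be joined to an algebraic one through such pairs.
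\end{lemma}

\begin{proof}
The curves $C$ and $C'$ meet only at $z_C$. So Lemma \ref{lem:reg}(2) makes $J$ integrable near $C$ without changing it near $C'$. Contract $C$ to a point $p$. The resulting pair is separated, and $C'$ becomes a conic tangent to $E$ at $p$. Thus $p$ is a special point, distinct from all the others.

By Lemma \ref{lem:sep}, join this pair to a very general algebraic one through regular separated pairs. Along a generic such path, the special points stay distinct. Follow $p$ along the path, and blow it up.
\end{proof}

\subsection{Two-parameter families}

\begin{proposition}\label{prop:two}
Monotone pairs of degree $d\geq3$ satisfy $(*_2)$.
\end{proposition}

\begin{proof}
We use descending induction from degree $7$. Take a family of degree $d\le6$ over $D^2$, and contract an exceptional curve. This gives a family of degree $d+1\geq4$, with a section $p$. By induction, extend it to a regular family over $B=D^2\times[0,1]$ which is algebraic on the top and independent of height on the side. It is enough to find such an extension over which $p$ extends to a section avoiding all the $z_C$.

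Let $\Gamma\subset B$ be the set of pairs which are not separated. For algebraic pairs, $z_C=z_{C'}$ is the hypersurface $\phi(C-C')=0$, where $C\cdot C'=1$. The class $C-C'$ has square $-4$. It determines $C$, as the only exceptional class whose product with it is $-2$. So different coincidences define hypersurfaces with no common component.

Deform the algebraic parts slightly, and then make the family generic. We may then assume the following.
\begin{itemize}
\item $\Gamma$ is a one-manifold with ends on the top and bottom.
\item At each point of $\Gamma$ there is exactly one coincidence, cut out transversally.
\item Height is a Morse function on $\Gamma$, and the vertical line through each critical point meets $\Gamma$ nowhere else.
\end{itemize}

\emph{Removing a local maximum.} Let $x$ be a local maximum, at which $z_C=z_{C'}$. Let $\Delta$ be a small horizontal disc just below $x$, meeting $\Gamma$ twice. The family over the cylinder above $\Delta$ is a deformation of the family over $\Delta$ to an algebraic one. We replace it by a deformation in which the two points of $\Delta\cap\Gamma$ persist to the top.

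Let $y$ be a point just above $x$, and $\sigma$ the vertical path from $y$ to the top. Choose coordinates $(z_C-z_{C'},\tau)\in\bC\times\bR$ near $x$, with $\tau(x)=\tau(y)=0$.

By Lemma \ref{lem:wall}, there is a path $\rho$ from the pair at $x$ to an algebraic pair, along which $z_C=z_{C'}$ is the only coincidence. Perturbations of $J$ move $z_C-z_{C'}$ in any direction. So we can thicken $\rho$ to a path of small two-parameter families, on each of which $z_C-z_{C'}$ is a coordinate. We take the first of these to be $\{\tau=0\}$, and the last to be algebraic. We choose $\Delta$ and $y$ close enough to $x$ to fit in this thickening.

Now deform $\Delta$ in three stages.
\begin{enumerate}
\item Shrink its boundary to $y$, across a dome passing above $x$.
\item Flatten it into $\{\tau=0\}$, by scaling $\tau$.
\item Carry it along the thickening of $\rho$, keeping $z_C-z_{C'}$ fixed.
\end{enumerate}
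Throughout, the only pairs which are not separated lie over the two original points of $\Delta\cap\Gamma$. The final family is algebraic.

In the third stage, the boundary traces a path $\sigma'$ of separated pairs from $y$ to an algebraic pair. By Lemma \ref{lem:sep}, applied to $\sigma^{-1}\sigma'$, the paths $\sigma'$ and $\sigma$ are homotopic through separated pairs, with $y$ fixed and the other end remaining algebraic. The side of the cylinder is homotopic in $B\setminus\Gamma$, in the same sense, to the dome followed by $\sigma$. Inserting these two homotopies in a collar, we make our deformation agree with the old one on the side of the cylinder, and glue it in. This replaces the maximum by two vertical strands, and changes $\Gamma$ nowhere else.

\emph{Extending the section.} We may now assume that $\Gamma$ has no local maxima. Let $G$ be the union of the bottom disc, $\Gamma$, and the vertical segments joining the local minima to the bottom. The allowed centres form an open set $P\subset B\times E$ with connected fibres. So $p$ extends along the edges of $G$, and then over a regular neighbourhood of $G$.

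The two strands leaving a local minimum form a Y with the segment beneath it. Sliding each fork down to the bottom shows that our neighbourhood is isotopic to a neighbourhood of the bottom disc together with a braid. Its complement in $B$ is therefore a collar on its frontier. Over this complement $P$ is a fibre bundle, so the section extends over all of $B$. Blowing up along it gives the required deformation.
\end{proof}

With Section \ref{sec:surj} and Proposition \ref{prop:red}, this proves Theorem \ref{thm:main}(2).

\section{Applications}\label{sec:app}

\subsection{The Torelli group}

A compactly supported diffeomorphism $\psi$ has a variation
$$\var\psi\colon H_2(M,\partial M)\to H_2(M),\qquad [c]\mapsto[\psi(c)-c].$$
We identify $H_2(M,\partial M)$ with $H_2(X,E)$. As $X$ is simply connected, the boundary map $\partial\colon H_2(X,E)\to H_1(E)$ is onto, and the tube map $\Tube\colon H_1(E)\to H_2(M)$ is injective.

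\begin{proposition}\label{prop:torelli}
The subgroup of $\pi_0\Symp_c(M)$ with zero variation is generated by squares of Dehn twists in vanishing cycles.
\end{proposition}

\begin{proof}
Squared Dehn twists are smoothly trivial \cite{Se}, so they have zero variation. Conversely, suppose $\var\psi=0$. By Theorem \ref{thm:main}(1), $\psi$ is the monodromy of a loop in $\bS$. It acts trivially on $H_2(X)$, so this loop lifts to a loop $\ell$ in $\tilde\bS\subset\mathbf T$.

For $c\in\Pic X$, the periods $\phi(c)$ along $\ell$ trace a loop in $\Pic E$, which gives a class in $H_1(E)$. Up to sign, $\var\psi(c)$ is the tube over this class. One sees this on generators of $\Pic X$, by representing $c$ by a loop of curves transverse to $E$ and following their intersection points with $E$. Hence $\ell$ is null-homotopic in $A$. It is therefore a product of meridians of the root hypersurfaces and a power of the fibre loop of $\mathbf T$.

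A general point of a root hypersurface is a surface with a single $(-2)$ curve, and the nearby family is the simultaneous resolution of a node. So the monodromy of a meridian is the square of the Dehn twist in a vanishing cycle \cite{Se}. The $n$th power of the fibre loop rotates the normal bundle $n$ times. Its monodromy is the $n$th power of the boundary twist, whose variation is $\pm n\Tube\circ\,\partial$. Hence $n=0$.
\end{proof}

\subsection{Generators}

We use the following results of Hacking and Keating \cite[\S\S4--6, Theorem 7.1]{HK}. There is a diffeomorphism $M\cong U=Y\setminus D$. Let $\gamma$ be the class of an almost-toric fibre, and $L_0$ the reference section. Then
$$H_2(M)/\bZ\gamma=Q,\qquad H_2(M,\partial M)=\bZ[L_0]\oplus\gamma^\perp,\qquad \gamma^\perp=\Pic U.$$
\begin{enumerate}
\item[(a)] For each $l\in Q$ there is a Lagrangian translation which acts trivially on $\Pic U$, and whose variation sends $[L_0]$ to $l$ modulo $\gamma$.
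\item[(b)] Nodal slide recombinations and Dehn twists realise the action of every element of $\Adm$ on $\Pic U$.
\item[(c)] Translations and recombinations form a subgroup $Q\rtimes\Adm/W$ of $\pi_0\Symp_c(M)$, which meets $\Br$ in $\langle\Phi\rangle$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Finite generation follows from Theorem \ref{thm:main}(1), as $\bS$ is a variety.

Let $\psi\in\Symp_c(M)$. Extend it by the identity to a diffeomorphism of $Y$. It induces an isometry $g$ of $\Pic Y$ fixing the components of $D$. Since $D$ is semi-definite, every such isometry is admissible \cite[\S5]{Fr}. By (b), after composing with recombinations and twists, we may assume that $g$ acts trivially on $\Pic U$. Then $gx-x$ lies both in $Q$ and in the span of the components of $D$. So $gx=x+\lambda(x)[D]$ for a linear form $\lambda$. As $g$ is an isometry, $\lambda(x)(D\cdot x)=0$ for all $x$, and hence $g=1$.

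Thus $\var\psi$ maps $\gamma^\perp$ into $\bZ\gamma$. The same argument applies to translations. By (a), after composing with a translation, we may assume that $\var\psi(x)=\nu(x)\gamma$ for all $x$, where $\nu$ is a linear form. Every variation satisfies
$$2\,x\cdot\var\psi(x)+\var\psi(x)^2=0.$$
Since $\gamma^2=0$, this gives $\nu(x)(x\cdot\gamma)=0$ for all $x$, and hence $\nu=0$. By Proposition \ref{prop:torelli}, $\psi$ is now a product of Dehn twists.

So the three families generate $\pi_0\Symp_c(M)$. The subgroup $\Br$ is normal, and the description of the quotient follows from (c).
\end{proof}

\end{document}
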